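\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,booktabs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\dif}{\mathrm d}

\begin{document}

\title{Failure of Eguchi--Kawai reduction at weak coupling}
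\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the large $N$ Eguchi--Kawai reduction of $U(N)$ lattice Yang--Mills theory fails at weak coupling in every dimension $d\ge3$. It fails on every fixed torus, for the quenched model, and for the twisted model with an open dense set of twists. In each case center symmetry is spontaneously broken and the free energy differs from that of the infinite lattice. The central estimate comes from conditional loop equations that include open Wilson lines. It turns the one-loop effective potential into a non-perturbative inequality, uniform in $N$ and in the volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article concerns the Eguchi--Kawai conjecture, according to which lattice Yang--Mills theory at $N=\infty$ does not depend on the volume. In its original form it says that the infinite lattice can be replaced by a single site, that is, by an integral over $d$ unitary matrices.

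Eguchi and Kawai \cite{EK82} reached this conclusion by comparing the Makeenko--Migdal equations of the two models. The equations differ only by terms containing open Wilson lines, whose endpoints become identified in the small volume. These terms vanish unless the center symmetry $U(1)^d$ is spontaneously broken. Bhanot--Heller--Neuberger \cite{BHN82} and Kazakov--Migdal \cite{KM82} argued from a one-loop calculation that it is broken at weak coupling when $d\ge3$. Kiskis--Narayanan--Neuberger \cite{KNN03} later observed the same breaking numerically on larger tori.

Two repairs were proposed almost at once: the quenched model \cite{BHN82,GK82} and the twisted model \cite{GO83}. Some twenty-five years later, simulations at larger $N$, supported by semiclassical arguments, indicated that both fail as well. See \cite{TV07,AHHI08} for the twisted model and Bringoltz--Sharpe \cite{BS08} for the quenched model. Gonz\'alez-Arroyo and Okawa \cite{GO10} then proposed twists that stay away from zero as $N\to\infty$, and \cite{CG17} argued that the arithmetic nature of the twist matters. Other proposals use adjoint fermions \cite{KUY07} or double-trace terms \cite{UY08}.

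In dimension $d\ge3$, the published rigorous theory of the large $N$ limit concerns strong coupling. See \cite{CGM09} for finitely many matrices, \cite{Cha19,Jaf16,SZZ23} for the lattice, and \cite{Lem26} for the heat kernel action and a recent overview. In two dimensions the torus was treated in \cite{DL23}. At weak coupling, the closest results that we know are the following: the free energy asymptotics of Chatterjee \cite{Cha16} and the convergence of Yang--Mills matrix integrals \cite{AW01}, both at fixed $N$, and the analysis of Hermitian commutator models with a confining potential in \cite{GM22}. We know of no proof, for any $d\ge3$, that decides the reduction at weak coupling in its original, quenched or twisted form. We give such proofs here.

To define the models, let $\Lambda=(\Z/L\Z)^d$ with $L\ge1$, and put $\cN=N^2L^d$. A configuration assigns a matrix $Q_j(x)\in U(N)$ to the edge from $x$ to $x+e_j$. We write $\tr=\frac1N\Tr$, and $\avg$ for the average over $x\in\Lambda$. For matrix fields on $\Lambda$ we set
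\[
\langle X,Y\rangle=\avg\Re\tr(XY^*),\qquad \|X\|_p=(\avg\tr|X|^p)^{1/p},
\]
and $\|X\|$ denotes the largest operator norm of the matrices $X(x)$.

\begin{definition}[Wilson loops and lines]
A \emph{word} $w$ is a finite sequence in the letters $\pm1,\dots,\pm d$. It describes a path in $\Z^d$ with displacement $[w]\in\Z^d$. We call $w$ a \emph{loop} if $[w]=0$ and an \emph{open line} otherwise. Let $Q_w(x)$ be the product of the edge matrices along this path, started at $x$ and projected to $\Lambda$. Reversed edges carry the inverse matrix. Set
\[
W_w(x)=\tr Q_w(x)\quad\text{if }[w]\in L\Z^d,\qquad W_w(x)=0\quad\text{otherwise}.
\]
The word $j^L$, consisting of $L$ letters $j$, gives the \emph{Polyakov loop} in direction $j$.
\end{definition}

Let $P_{jk}=Q_{(j,k,-j,-k)}$ be the plaquette field and $F_{jk}=P_{jk}-I$. The Wilson action, the Yang--Mills measure in the 't~Hooft scaling, and the free energy are
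\begin{equation}\label{e:model}
S=\frac12\sum_{j<k}\|F_{jk}\|_2^2,\qquad
\dif\PP\propto e^{-\cN\beta S}\,\dif Q,\qquad
f_{N,L}(\beta)=\frac1{\cN}\log\int e^{-\cN\beta S}\,\dif Q ,
\end{equation}
where $\dif Q$ is the product of Haar probability measures. Up to a constant, the exponent is $N\beta\sum_p\Re\Tr Q_p$. We write $f_{N,\infty}=\lim_{L\to\infty}f_{N,L}$. There are three single-site models.

\begin{enumerate}
\item The \emph{Eguchi--Kawai model} is \eqref{e:model} with $L=1$. We then write $U_j$ for $Q_j$, so that $\|F_{jk}\|_2=\|[U_j,U_k]\|_2$.
\item The \emph{quenched model} has the same action, but $U_j=V_jD_jV_j^*$ and only the $V_j\in U(N)$ are integrated. The $D_j$ are fixed diagonal unitaries whose empirical eigenvalue distributions converge to the uniform law on the circle. Its free energy is denoted by $f^{\rm q}_N$.
\item The \emph{twisted model} with twist $\theta=(\theta_{jk})_{j<k}$, $\theta_{jk}\in\mathbb R/\Z$, has the action $S^\theta=\frac12\sum_{j<k}\|e^{-2\pi i\theta_{jk}}P_{jk}-I\|_2^2$. Its free energy is denoted by $f^\theta_N$.
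\end{enumerate}

We first record that reduction holds at strong coupling. This is essentially a consequence of the methods of \cite{CGM09,Cha19}, and we include a short proof to complete the picture.

\begin{theorem}\label{t:strong}
Let $d\ge2$ and $0\le\beta\le10^{-5}/d$. There are numbers $\phi(w)$, equal to zero for open lines, such that $\sup_{L,x}\E|W_w(x)-\phi(w)|^2\to0$ as $N\to\infty$. Moreover $f_{N,L}-f_{N,\infty}\to0$ for every $L$.
\end{theorem}

Our main results concern weak coupling, and are summarized in the following table.

\begin{center}
\begin{tabular}{lll}
\toprule
\textbf{Model} & \textbf{Behaviour at large $\beta$} & \textbf{Theorem}\\
\midrule
Torus of side $L\ge1$ & Polyakov loops are nearly scalar & \ref{t:torus}\\
Quenched & $U_k$ is nearly a multiple of $U_j^{\pm1}$ & \ref{t:quenched}\\
Twisted, nearly rational twist & the spectrum of $U_1$ is not uniform & \ref{t:twisted}\\
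\bottomrule
\end{tabular}
\end{center}

Throughout, ``for large $N$'' means for all $N$ above a threshold that may depend on $\beta$ and on the other fixed parameters. Put
\[
\gamma(\beta)=-\tfrac12\log\beta-\tfrac34,\qquad
\mathcal E_d=\int_{[0,2\pi]^d}\log\Big(\sum_{j=1}^d(2-2\cos k_j)\Big)\frac{\dif k}{(2\pi)^d}.
\]

\begin{theorem}\label{t:torus}
Let $d\ge3$, $L\ge1$ and $\delta\in(0,1)$. There are $\eta,C,\beta_1>0$ such that, for $\beta\ge\beta_1$ and large $N$,
\begin{equation}\label{e:collapse}
\PP\big(|W_{j^L}(x)|\le1-\delta\big)\le(C\beta^{-\eta})^{N^2}\qquad\text{for all }j,x,
\end{equation}
and
\begin{equation}\label{e:fL}
\Big|f_{N,L}+\Big(\frac{d-1}2-\frac{d-2}{4L^d}\Big)\log\beta\Big|\le C,
\qquad f_{N,L}-f_{N,\infty}\ge\frac{d-2}{4L^d}\log\beta-C .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:quenched}
Let $d\ge3$ and $\delta\in(0,1)$. There are $c,\beta_1>0$ such that, for $\beta\ge\beta_1$ and large $N$, the quenched model satisfies
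\begin{equation}\label{e:lock}
\max\big(|\tr U_jU_k^{-1}|,\ |\tr U_jU_k|\big)>1-\delta\qquad\text{for all }j<k
\end{equation}
with probability at least $1-e^{-cN^2}$. Moreover $\mathcal E_d>\log d$, and for the same $\beta$ and $N$,
\begin{equation}\label{e:fq}
\Big|f_N^{\rm q}-(d-1)\gamma(\beta)+\frac{d-2}2\log d\Big|\le\delta,
\qquad
f_{N,\infty}\le(d-1)\gamma(\beta)-\frac{d-2}2\,\mathcal E_d+\delta .
\end{equation}
\end{theorem}

\begin{theorem}\label{t:twisted}
Let $d\ge3$, and let $\theta$ have rational entries. There are $c,\beta_1>0$ with the following property. For each $\beta\ge\beta_1$ there is $K$ such that, for large $N$ and every twist $\theta'$ with $|\theta'-\theta|\le c/\beta$, the model with twist $\theta'$ satisfies
\[
f_N^{\theta'}\ge f_{N,\infty}+1,\qquad
\PP\Big(\max_{1\le k\le K}|\tr U_1^k|\le\frac1K\Big)\le e^{-N^2}.
\]
In particular, the limiting twists for which reduction holds at all couplings form a nowhere dense set.
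\end{theorem}

\begin{remark}
Each free energy vanishes at $\beta=0$, and its derivative is minus the mean action. A discrepancy of free energies therefore rules out that the plaquette expectations agree, as $N\to\infty$, for almost every $\beta$. So reduction fails already for the smallest Wilson loop.
\end{remark}

\begin{remark}
Adding to the exponent a function bounded by $KN^2$ changes probabilities by a factor at most $e^{2KN^2}$. Hence \eqref{e:collapse} persists under every such deformation with $K$ independent of $\beta$. It also holds for the original twist $\theta_{jk}=N^{-1/2}$ of \cite{GO83} in $d=4$, which changes the exponent by $o(N^2)$.
\end{remark}

The method starts from two ideas of Shen, Smith and Zhu \cite{SSZ25}. They derive loop equations from the Langevin dynamics of some variables with the others frozen, and they close the system by admitting open Wilson lines. Their lines end on a Higgs field, while ours are closed up by the periodicity of the lattice. Freezing all edges but one gives Theorem~\ref{t:strong}. The main new step is to freeze only the edges in one direction. The loop equation then becomes an equipartition inequality whose right side is a sum over loops and open lines. Integrating it along an interpolation of the action produces the one-loop determinant of \cite{BHN82} as an upper bound (Proposition~\ref{p:oneloop}), without an expansion around any minimizer. This gives Theorem~\ref{t:quenched}, where the competing phases differ only at one-loop order. In Theorems~\ref{t:torus} and~\ref{t:twisted} they differ at order $\log\beta$, and volume estimates for the same conditional measures suffice. The source of that logarithm, namely constant modes of size $\beta^{-1/4}$, is well known in physics; see \cite{CGJK85}.

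Section~\ref{s:sde} sets up the conditional dynamics, and Section~\ref{s:loop} derives the loop equations. Section~\ref{s:vol} contains the volume estimates. The weak coupling theorems are proved in Section~\ref{s:proofs}.

Our values of $\beta_1$ are far from the numerically observed ones, and we do not prove that the large $N$ limits exist at weak coupling. We also leave open whether reduction holds for badly approximable twists, for light adjoint fermions, or for deformations that grow with $\beta$.

\section{Conditional dynamics}\label{s:sde}

\subsection{Conditional SDEs}

Let $(v_\alpha)$ be an orthonormal basis of $\mathfrak u(N)$ for the inner product $\Re\Tr(XY^*)$. We use the standard identities
\begin{equation}\label{e:magic}
\sum_\alpha v_\alpha Av_\alpha=-\Tr(A)I,\qquad
\sum_\alpha\Tr(v_\alpha A)\Tr(v_\alpha B)=-\Tr(AB).
\end{equation}
Fix a set $E$ of edges and a smooth function $\cA$. Consider a probability measure proportional to
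\[
e^{-\cN\cA}\,\dif\pi\prod_{e\in E}\dif Q_e ,
\]
where $\pi$ is an arbitrary probability measure for the edges outside $E$. Given those edges, the conditional law is reversible for the Langevin dynamics
\[
\dif Q_e=-\cN\nabla_e\cA\,\dif t+\sqrt2\,\dif B_e\circ Q_e,\qquad e\in E,
\]
where the $B_e$ are independent Brownian motions in $\mathfrak u(N)$.

For $V=(V_e)_{e\in E}$ with $V_e\in\mathfrak u(N)$, let $\partial_V$ be the derivation with $\partial_VQ_e=V_eQ_e$. If $X=(X_e)_{e\in E}$ depends smoothly on $Q$, let $\dv X$ be the trace of the linear map $V\mapsto\partial_VX$.

\begin{lemma}\label{l:ibp}
One has $\cN\,\E[\partial_X\cA]=\E[\dv X]$. The identity extends linearly to $X$ with values in all complex matrices.
\end{lemma}

\begin{proof}
Write $X_e=\sum_\alpha X^{e,\alpha}v_\alpha$, and let $\partial_{e,\alpha}$ be the derivative along $v_\alpha$ at $e$. Invariance of Haar measure gives $\int\partial_{e,\alpha}(X^{e,\alpha}e^{-\cN\cA})\,\dif Q_e=0$. Integrate over the other edges, and sum over $e$ and $\alpha$.
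\end{proof}

When $X$ is the gradient of an observable, this is the expectation of It\^o's formula for the stationary conditional dynamics, as used in \cite{SSZ25}. For general $X$ it expresses reversibility.

\subsection{Covariant differences}

On matrix fields define
\[
(T_jZ)(x)=Q_j(x)Z(x+e_j)Q_j(x)^*,\qquad \nabla_j=T_j-1,\qquad M_j=\nabla_j^*\nabla_j=2-T_j-T_j^* .
\]
The $T_j$ are unitary, and they preserve all our norms and the class of anti-Hermitian fields. Let $T_w$ be their product along a word $w$, with $T_{-j}=T_j^*$. Matrix fields form a complex space of dimension $\cN$, and we write $\cT$ for the normalized trace of operators on it. The map $Z\mapsto A(\cdot)Z(\cdot+y)B(\cdot)$ has normalized trace
\begin{equation}\label{e:trace}
\avg(\tr A\,\tr B)\quad\text{if }y\in L\Z^d,\qquad 0\quad\text{otherwise}.
\end{equation}
In particular,
\begin{equation}\label{e:Tw}
\cT(T_w)=\avg|W_w|^2 .
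\end{equation}
This is how open lines enter our estimates. If $w$ is a loop, then $Q_w$ is a product of boundedly many conjugates of plaquettes and their inverses, so
\begin{equation}\label{e:loopsmall}
\|Q_w-I\|_2\le C_w\sqrt S .
\end{equation}
Put $G_{jk}=\frac12(P_{jk}-P_{jk}^{-1})$. This field is anti-Hermitian, $G_{kj}=-G_{jk}$, and
\[
\|G_{j k}\|_2\le\|F_{jk}\|_2,\qquad \|G_{jk}-F_{jk}\|_1=\tfrac12\|F_{jk}\|_2^2 .
\]

\begin{lemma}\label{l:calc}
For all directions $i,j,k$, with an absolute constant $C$,
\begin{gather}
\partial_VP_{jk}=(V_j+T_jV_k)P_{jk}-P_{jk}(T_kV_j+V_k),\label{e:varP}\\
\partial_V\tfrac12\|F_{jk}\|_2^2=\langle G_{jk},\nabla_jV_k-\nabla_kV_j\rangle,\label{e:varS}\\
\|[\nabla_i,\nabla_j^*]Z\|_2\le C\sqrt S\,\|Z\|,\label{e:comm}\\
\|\nabla_iG_{jk}-\nabla_jG_{ik}+\nabla_kG_{ij}\|_1\le CS .\label{e:bianchi}
\end{gather}
\end{lemma}

\begin{proof}
The Leibniz rule gives \eqref{e:varP}. Since $\frac12\|F_{jk}\|_2^2=1-\avg\Re\tr P_{jk}$, \eqref{e:varS} follows. Next, $[\nabla_i,\nabla_j^*]=T_iT_j^*-T_j^*T_i$, and the two parallel transports involved differ by one plaquette. This gives \eqref{e:comm}.

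The left side of \eqref{e:bianchi} vanishes if two indices coincide. Otherwise, reversing the order of the steps $i,j,k$ in the two possible ways gives
\[
P_{ij}\,(T_jP_{ik})\,P_{jk}=(T_iP_{jk})\,P_{ik}\,(T_kP_{ij}).
\]
Substitute $P=I+F$. The terms with at least two factors $F$ have $\|\cdot\|_1$ norm at most $CS$. The linear terms give \eqref{e:bianchi} with $F$ in place of $G$, and replacing $F$ by $G$ costs at most $CS$.
\end{proof}

\section{Loop equations with open lines}\label{s:loop}

We treat the dynamics of a single edge first, and then that of all edges transverse to a given direction.

\subsection{A single edge}

Let $w$ be a word whose first letter $j$ is positive. With all variables based at $x$, define
\begin{equation}\label{e:G}
\cG_w=W_w+\sum_{\substack{w=ab,\ a\ne\emptyset\\ b\text{ begins with }j}}W_aW_b
-\sum_{\substack{w=ab\\ a\text{ ends with }-j}}W_aW_b
+\frac\beta2\sum_p\big(W_{pw}-W_{p^{-1}w}\big).
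\end{equation}
The last sum runs over the $2(d-1)$ plaquette words beginning with $j$. The two middle sums are the splittings, in which $a$ and $b$ may be open lines. With our conventions, \eqref{e:G} has the same form for every $L$.

\begin{lemma}\label{l:MM}
One has $\E|\cG_w|^2\le CN^{-2}$, where $C$ depends only on $d$, $\beta$ and the length of $w$.
\end{lemma}

\begin{proof}
If $[w]\notin L\Z^d$, every term of \eqref{e:G} is zero. Otherwise let $e$ be the first edge of the path. Apply Lemma~\ref{l:ibp} with $E=\{e\}$, $\cA=\beta S$ and $X_e=h\sum_\alpha\tr(v_\alpha Q_w)v_\alpha$, where $h$ is a scalar function.

A letter $j$ following $a$, or a final letter $-j$ of $a$, traverses $e$ exactly when $[a]\in L\Z^d$. Also
\[
-\cN\beta\,\partial_{e,\alpha}S=\frac{N\beta}2\sum_p\Tr\big(v_\alpha(Q_p-Q_{p^{-1}})\big).
\]
Hence \eqref{e:magic} gives
\[
\E[h\,\cG_w]=\frac1N\sum_\alpha\E\big[\partial_{e,\alpha}h\,\tr(v_\alpha Q_w)\big].
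\]
Take $h=\overline{\cG_w}$. Then $\partial_{e,\alpha}h$ is a sum of boundedly many terms $\tr(v_\alpha A)$, with $\|A\|$ bounded and $A$ independent of $\alpha$. The claim follows from $\sum_\alpha\tr(v_\alpha A)\tr(v_\alpha Q_w)=-N^{-1}\tr(AQ_w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strong}]
Take two independent models with parameters $(N,L)$ and $(N',L')$, and set
\[
\delta_n=\limsup_{N,N'\to\infty}\ \sup_{L,L',x,x',\,|w|\le n}\big(\E|W_w(x)-W'_w(x')|^2\big)^{1/2}.
\]
Then $\delta_0=0$ and $\delta_n\le2$. After a cyclic rotation, and an inversion if necessary, a nonempty word begins with a positive letter. Subtract the two copies of \eqref{e:G}. In the second splitting sum, $a=ja'(-j)$ and $W_a(x)=W_{a'}(x+e_j)$. So in each splitting sum both factors are shorter than $w$, and each factor takes a given length at most once. Lemma~\ref{l:MM} yields
\[
\delta_n\le4\sum_{i<n}\delta_i+2(d-1)\beta\,\delta_{n+4}.
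\]
Thus $s=\sup_n9^{-n}\delta_n$ satisfies $s\le(\frac12+2d\beta\,9^4)s$, which forces $s=0$.

By independence, $W_w(x)$ converges in $L^2$ to a constant $\phi(w)$, uniformly in $L$ and $x$. Taking $L>|w|$ shows that $\phi(w)=0$ for open lines. The statement about free energies follows by integrating $\partial_\beta f_{N,L}=-\E S$.
\end{proof}

\subsection{The transverse edges}\label{s:oneloop}

From now on $d\ge3$. Let $E$ be the set of edges in directions $2,\dots,d$, and let $\pi$ be any probability measure for the edges in direction $1$. In this subsection $\int$ denotes integration against $\pi\otimes$Haar. For $t\in[0,1]$ put
\begin{gather*}
S^\parallel=\frac12\sum_{k\ge2}\|F_{1k}\|_2^2,\qquad S^\perp=S-S^\parallel,\qquad S_t=S^\parallel+tS^\perp,\\
M_\perp=\sum_{j\ge2}M_j,\qquad\cM_t=M_1+tM_\perp .
\end{gather*}
The spectrum of $\cM_t$ lies in $[0,4d]$. For an integer $n\ge1$ define the polynomials
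\[
p_n(y)=\frac{1-(1-y/4d)^n}{y},\qquad \ell_n(y)=\int_0^yp_n .
\]
On $(0,4d]$ we have $0\le yp_n(y)\le1$, and $p_n(y)\uparrow1/y$ as $n\to\infty$. Set
\begin{equation}\label{e:Psi}
\Psi_t=\frac{d-2}2\,\cT\big[\ell_n(\cM_t)-\ell_n(M_1)\big],
\qquad\text{so that}\qquad
\partial_t\Psi_t=\frac{d-2}2\,\cT\big[M_\perp p_n(\cM_t)\big].
\end{equation}
Thus $\Psi_1$ is a regularized logarithm of the one-loop determinant. By \eqref{e:Tw}, it is a linear combination of the quantities $\avg|W_w|^2$ with $|w|\le n$.

Let $\E_t$ be the expectation for the weight $e^{-\cN(\beta S_t-\Psi_t)}$. In this subsection $C$ depends only on $d$ and $n$, and $C_m$ depends also on $m$.

\begin{lemma}[Equipartition]\label{l:equi}
For all $N$, $L$, $\pi$, $\beta>0$, $t\in[0,1]$ and integers $m\ge1$,
\[
\E_t\big[\partial_t\Psi_t-\beta S^\perp\big]\le\frac Cm\big(1+\beta\,\E_tS\big)+C_m(\E_tS)^{1/2}.
\]
\end{lemma}

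\begin{proof}
For $j,k\ge2$ define
\[
Y_{jk}=\frac{P_{jk}^m-P_{jk}^{-m}}{2m},\qquad Z_{jk}=p_n(\cM_t)Y_{jk},\qquad X_k=\sum_{j\ge2}\nabla_j^*Z_{jk}.
\]
These fields are anti-Hermitian, and $Z_{kj}=-Z_{jk}$. Winding $m$ times around the plaquette acts as a cutoff:
\[
\|Y_{jk}\|_2\le\|F_{jk}\|_2,\qquad \|Y_{jk}\|+\|Z_{jk}\|+\|X_k\|\le C/m .
\]
Lemma~\ref{l:ibp} gives
\begin{equation}\label{e:SD}
\E_t\big[\beta\,\partial_XS_t-\partial_X\Psi_t\big]=\cN^{-1}\E_t[\dv X].
\end{equation}
Since $|\partial_XW_w|\le|w|\max_k\|X_k\|$, we have $|\partial_X\Psi_t|\le C/m$. It remains to estimate the other two terms.

\emph{The drift.} Put $t_1=1$ and $t_i=t$ for $i\ge2$. Write $\approx$ for equality up to an error at most $CS/m$. In the following display $i$ runs over $1,\dots,d$, while $j,k$ run over $2,\dots,d$. We use \eqref{e:varS}, then \eqref{e:comm}, then antisymmetry, and then \eqref{e:bianchi}:
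\begin{align*}
\partial_XS_t&=\sum_{i,k}t_i\langle G_{ik},\nabla_iX_k\rangle
=\sum_{i,j,k}t_i\langle G_{ik},\nabla_i\nabla_j^*Z_{jk}\rangle
\approx\sum_{i,j,k}t_i\langle\nabla_jG_{ik},\nabla_iZ_{jk}\rangle\\
&=\sum_it_i\sum_{j<k}\langle\nabla_jG_{ik}-\nabla_kG_{ij},\nabla_iZ_{jk}\rangle
\approx\sum_it_i\sum_{j<k}\langle\nabla_iG_{jk},\nabla_iZ_{jk}\rangle\\
&=\sum_{j<k}\langle G_{jk},\cM_tp_n(\cM_t)Y_{jk}\rangle .
\end{align*}
As $0\le\cM_tp_n(\cM_t)\le1$, the last sum is at most $\sum_{2\le j<k}\|F_{jk}\|_2^2=2S^\perp$. Hence
\begin{equation}\label{e:drift}
\partial_XS_t\le2S^\perp+CS/m .
\end{equation}

\emph{The divergence.} By the Leibniz rule, $V\mapsto\partial_VX$ is a sum of at most $C_m$ maps of the form $V_l\mapsto A(\cdot)V_l(\cdot+y)B(\cdot)$, with bounded matrix fields $A$ and $B$. Suppose that $A$ or $B$ contains a factor $Y_{jk}$, or a factor $P_{jk}^r-I$ with $|r|\le m+1$. Then by \eqref{e:trace} the map contributes at most $C_m\sqrt S$ in absolute value to $\cN^{-1}\dv X$.

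This covers the terms in which the derivative falls on one of the operators $T_i^{\pm1}$. It also allows us to replace $P_{jk}$ by $I$ in the expression for $\partial_VY_{jk}$ given by \eqref{e:varP}, which leaves $\nabla_jV_k-\nabla_kV_j$. What remains is the map
\[
(V_k)_{k\ge2}\longmapsto\Big(\sum_{j\ge2}\nabla_j^*\,p_n(\cM_t)\,(\nabla_jV_k-\nabla_kV_j)\Big)_{k\ge2}.
\]
Its $k$-th diagonal block is $\sum_{j\ge2,\,j\ne k}\nabla_j^*p_n(\cM_t)\nabla_j$. Since $\nabla_j\nabla_j^*=M_j$, its trace is $(d-2)\,\cN\,\cT[M_\perp p_n(\cM_t)]$. Therefore
\begin{equation}\label{e:div}
\big|\cN^{-1}\dv X-2\,\partial_t\Psi_t\big|\le C_m\sqrt S .
\end{equation}
Inserting \eqref{e:drift} and \eqref{e:div} in \eqref{e:SD} proves the lemma.
\end{proof}

\begin{proposition}[One-loop inequality]\label{p:oneloop}
Given $d,n,K$ and $\varepsilon>0$, there is $\beta_*$ such that the following holds for all $\beta\ge\beta_*$ and all $N,L,\pi$. If
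\begin{equation}\label{e:H}
\int e^{-\cN\beta S^\parallel/2}\le e^{K\cN}\int e^{-\cN\beta S},
\end{equation}
then
\begin{equation}\label{e:oneloop}
\int e^{-\cN(\beta S-\Psi_1)}\le e^{\varepsilon\cN}\int e^{-\cN\beta S^\parallel}.
\end{equation}
\end{proposition}

\begin{proof}
Let $g(t)=\cN^{-1}\log\int e^{-\cN(\beta S_t-\Psi_t)}$. Since $\Psi_0=0$, we must show that $g(1)\le g(0)+\varepsilon$. We have $g'(t)=\E_t[\partial_t\Psi_t-\beta S^\perp]$, and in particular $g'\le C$.

By Jensen's inequality, the bounds $S^\parallel\le S_t\le S$ and $|\Psi_t|\le C$, and \eqref{e:H},
\[
\tfrac12\beta\,\E_tS_t\le\cN^{-1}\log\E_te^{\cN\beta S_t/2}\le K+2C .
\]
For $t\ge t_0>0$ it follows that $\beta\,\E_tS\le K'/t_0$, where $K'=2K+4C$. Lemma~\ref{l:equi} then gives
\[
g(1)-g(0)\le Ct_0+\frac Cm\Big(1+\frac{K'}{t_0}\Big)+C_m\Big(\frac{K'}{t_0\beta}\Big)^{1/2}.
\]
Choose $t_0$ small, then $m$ large, and then $\beta_*$ large.
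\end{proof}

\section{Integrals over the unitary group}\label{s:vol}

\subsection{Haar measure}

We use three classical facts.

First, let $U=e^X$, where $X\in\mathfrak u(N)$ has eigenvalues $ix_a$ with $|x_a|<\pi$. With respect to Lebesgue measure on $\mathfrak u(N)$, Haar measure has density
\[
c_N\prod_{a<b}\Big(\frac{\sin((x_a-x_b)/2)}{(x_a-x_b)/2}\Big)^2,\qquad c_N=(2\pi)^{-N(N+1)/2}\prod_{k<N}k! .
\]
For $\|X\|\le1$ this density lies between $c_Ne^{-N^2\|X\|^2}$ and $c_N$. By Stirling's formula,
\begin{equation}\label{e:cN}
c_N\Big(\frac{2\pi}{N\beta}\Big)^{N^2/2}=e^{N^2\gamma(\beta)+o(N^2)}.
\end{equation}

Second, there are absolute constants $c,C>0$ such that, for $0<\epsilon\le1$,
\begin{equation}\label{e:ball}
(c\epsilon)^{N^2}\le\mathrm{Haar}\{\|U-I\|\le\epsilon\}\le(C\epsilon)^{N^2};
\end{equation}
see \cite{Sza98}.

Third, for $\beta\ge1$ the Gross--Witten integral satisfies \cite{GW80,Joh98}
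\begin{equation}\label{e:GW}
z_N(\beta):=\int e^{-N^2\beta\|U-I\|_2^2/2}\,\dif U=e^{N^2\gamma(\beta)+o(N^2)}.
\end{equation}

If $U$ has eigenvalues $u_a$, put $\Delta(U)=\frac1{N!}\prod_{a\ne b}|u_a-u_b|$. This is the Weyl density of the eigenvalues with respect to the uniform probability on the torus. The clock matrix $D=\mathrm{diag}(e^{2\pi ia/N})_{a=1}^N$ has $\Delta(D)=N^N/N!\ge1$.

\subsection{Commutators}

The next lemma bounds the conditional partition function of one matrix given another.

\begin{lemma}\label{l:J}
For fixed $\beta\ge1$, uniformly in $U\in U(N)$ and $|\omega|=1$,
\[
\int e^{-N^2\beta\|\omega UVU^*V^*-I\|_2^2/2}\,\dif V\le\frac{e^{N^2\gamma(\beta)+o(N^2)}}{\Delta(U)} .
\]
\end{lemma}

\begin{proof}
Expand $e^{N\beta(\Re\Tr P-N)}=\sum_\lambda a_\lambda\chi_\lambda(P)$ in irreducible characters, of dimensions $d_\lambda$. The exponential series shows that $a_\lambda\ge0$. Since $|\chi_\lambda|\le d_\lambda$, we have $a_\lambda\le d_\lambda z_N(\beta)$.

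By Schur orthogonality, the integral in the lemma is at most $\sum_\lambda a_\lambda|\chi_\lambda(U)|^2/d_\lambda$. Weyl's character formula gives $|\chi_\lambda(U)|^2\le N!/\Delta(U)$. It remains to bound $\sum_\lambda a_\lambda/d_\lambda$.

The weights with $\max_i|\lambda_i|\le N^3$ contribute at most $(2N^3+1)^Nz_N(\beta)$. The others arise only from terms of order greater than $N^3$ in the exponential series. Evaluating those terms at $P=I$ bounds their contribution by
\[
e^{-N^2\beta}\sum_{k>N^3}\frac{(N^2\beta)^k}{k!}\le e^{-N^3}
\]
for large $N$. Now use \eqref{e:GW}.
\end{proof}

Let $\varrho(U)=\min_{|\omega|=1}\|U-\omega I\|_2$. Then $\varrho(U)^2=2(1-|\tr U|)$ and $\varrho(UU')\le\varrho(U)+\varrho(U')$.

\begin{lemma}\label{l:orbit}
For $\delta\in(0,1)$ there are $\eta,C>0$ with the following property. For large $N$, all $\epsilon\in(0,1)$ and all unitaries $A,B$ with $\varrho(A),\varrho(B)\ge\delta$,
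\[
\mathrm{Haar}\{V:\|[A,VBV^*]\|_2\le\epsilon\}\le(C\epsilon^\eta)^{N^2}.
\]
\end{lemma}

\begin{proof}
We first pass to spectral projections by a standard co-area argument. Since $1-|\tr A|^2\ge\delta^2/2$, either the real or the imaginary part of $A$ has spectral variance at least $\delta^2/4$. Call it $H$, and let $h_a$ be its eigenvalues. Put $\Pi_s=1_{H>s}$ and $q(s)=\tr\Pi_s$.

The variance is at most $2\int_{-1}^1q(1-q)\,\dif s$. Hence $q(1-q)\ge c:=\delta^2/32$ on a set of $s$ of measure at least $\delta^2/4$. If $\|X\|_2\le1$, then in an eigenbasis of $A$,
\[
\int\|[\Pi_s,X]\|_2^2\,\dif s=\frac1N\sum_{a,b}|h_a-h_b|\,|X_{ab}|^2\le\|[A,X]\|_2 .
\]
So some $\Pi=\Pi_s$ has $\tr\Pi\in[c,1-c]$ and $\|[\Pi,X]\|_2^2\le4\delta^{-2}\|[A,X]\|_2$.

Apply this to $A$ with $X=VBV^*$, and then to $VBV^*$ with $X=\Pi$. On the event in the lemma we obtain spectral projections $\Pi$ of $A$ and $\Pi'$ of $B$, with traces in $[c,1-c]$, such that
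\[
\|[\Pi,V\Pi'V^*]\|_2^2\le\sigma:=C\sqrt\epsilon .
\]
There are at most $(N+1)^2$ possible pairs $(\Pi,\Pi')$, so we may fix one. We may assume $2\sigma/c\le1$, since otherwise the claim holds with $C$ large. Passing to complements and exchanging roles, we may also assume that the ranks $r,r'$ satisfy $cN\le r\le r'\le N/2$.

The eigenvalues $x_1,\dots,x_r$ of $\Pi V\Pi'V^*\Pi$ on the range of $\Pi$ have the Jacobi density \cite{Col05}, proportional to
\[
\prod_{a<b}(x_a-x_b)^2\prod_ax_a^{r'-r}(1-x_a)^{N-r-r'}\qquad\text{on }[0,1]^r.
\]
The integral of this function is at least $e^{-CN^2}$, as one sees by restricting to nearly equally spaced points in $[\frac14,\frac34]$. Also $\|[\Pi,V\Pi'V^*]\|_2^2=\frac2N\sum_ax_a(1-x_a)$. If this is at most $\sigma$, then at least $r/4$ of the $x_a$ lie within $2\sigma/c$ of the same endpoint of $[0,1]$. The displayed function is then at most $(2\sigma/c)^{c^2N^2/32}$ for large $N$. This proves the lemma.
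\end{proof}

\subsection{A lower bound}

\begin{lemma}\label{l:lower}
Let all entries of $\theta$ lie in $q^{-1}\Z/\Z$. There is $C=C(d,q)$ such that, for $\beta\ge C$ and large $N$,
\[
f_N^\theta\ge-\Big(\frac{d-1}2-\frac{d-2}{4q^{2d}}\Big)\log\beta-C .
\]
In particular $f_{N,1}\ge-\frac d4\log\beta-C$.
\end{lemma}

\begin{proof}
On functions on $(\Z/q\Z)^d$ define
\[
(g_k\psi)(y)=e^{2\pi i\sum_{j<k}\theta_{jk}y_j}\,\psi(y+e_k).
\]
These unitaries generate a finite group, and $g_jg_kg_j^*g_k^*=e^{2\pi i\theta_{jk}}$ for $j<k$. Put $n=\lfloor N/q^d\rfloor$ and $\Gamma_j=(g_j\otimes I_n)\oplus I\in U(N)$. The commutant $\mathcal C$ of the $\Gamma_j$ has dimension $m\ge n^2$.

Let $\mathsf E$ be the average of conjugation over the finite group. It is the orthogonal projection onto $\mathcal C$, it contracts the operator norm, and it commutes with multiplication by elements of $\mathcal C$. Moreover
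\begin{equation}\label{e:gap}
\|A-\mathsf EA\|\le C\max_j\|\Gamma_j^*A\Gamma_j-A\| .
\end{equation}

Put $\epsilon=\beta^{-1/2}$. Let $\mathcal K$ be the set of tuples $U_j=\Gamma_je^{X_j}$ with
\[
X_j\in\mathfrak u(N),\qquad \|\mathsf EX_j\|\le\sqrt\epsilon,\qquad \|X_j-\mathsf EX_j\|\le\epsilon .
\]
On $\mathcal K$ we have $U_j=\Gamma_ju_j+O(\epsilon)$ in operator norm, where $u_j=e^{\mathsf EX_j}\in\mathcal C$ and $\|u_j-I\|\le\sqrt\epsilon$. Hence $\|[u_j,u_k]\|\le2\epsilon$, and $S^\theta\le C\epsilon^2+C/N$. The same bound holds on the set $\mathcal O$ of all simultaneous conjugates of elements of $\mathcal K$.

The allowed values of $X_j$ contain the image of $\{\|X\|\le\frac12\}$ under $\sqrt\epsilon\,\mathsf E+\epsilon(1-\mathsf E)$. This map has determinant $\epsilon^{N^2-m/2}$. By \eqref{e:ball} and the bounds on the Haar density,
\[
\mathrm{Haar}(\mathcal K)\ge e^{-CN^2}\epsilon^{d(N^2-m/2)}.
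\]

Now suppose that $U$ and $U'=VUV^*$ both lie in $\mathcal K$. Then $\Gamma_j^*V\Gamma_ju_j-u_j'V=O(\epsilon)$. Apply $1-\mathsf E$ and put $V^\perp=V-\mathsf EV$. We obtain
\[
\|\Gamma_j^*V^\perp\Gamma_j-V^\perp\|\le C\epsilon+2\sqrt\epsilon\,\|V^\perp\| .
\]
For small $\epsilon$, \eqref{e:gap} gives $\|V^\perp\|\le C\epsilon$. By polar decomposition, $V$ is within $C\epsilon$ of the unitary group of $\mathcal C$. That group is a Lipschitz image of a ball of radius $\pi$ in an $m$-dimensional real normed space, so it is covered by $(C/\epsilon)^m$ balls of radius $\epsilon$. By \eqref{e:ball}, the set of such $V$ has measure at most $C^{N^2}\epsilon^{N^2-m}$. Consequently
\[
\mathrm{Haar}(\mathcal K)=\int_{\mathcal O}\mathrm{Haar}\{V:VUV^*\in\mathcal K\}\,\dif U\le C^{N^2}\epsilon^{N^2-m}\,\mathrm{Haar}(\mathcal O).
\]
Thus $\mathrm{Haar}(\mathcal O)\ge e^{-CN^2}\epsilon^{(d-1)N^2-(d-2)m/2}$. Restricting the partition function to $\mathcal O$ proves the lemma.
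\end{proof}

\section{Proofs at weak coupling}\label{s:proofs}

We begin with the single site and then pass to general tori, to twists, and to the quenched model.

One bound on the infinite lattice is used throughout. Discard from $S^\parallel$ the plaquettes that wrap around in direction $1$, and integrate the transverse edges one layer at a time. For Haar measure on all edges this gives
\begin{equation}\label{e:star}
\int e^{-\cN\beta S^\parallel}\,\dif Q\le z_N(\beta)^{(d-1)(L-1)L^{d-1}}.
\end{equation}
Hence, for $\beta\ge1$,
\begin{equation}\label{e:finf}
\limsup_{N\to\infty}f_{N,\infty}\le(d-1)\gamma(\beta).
\end{equation}

\subsection{A single site}

For $L=1$ write $Z(\beta;\cB)=\int_{\cB}e^{-N^2\beta S}\,\dif U$, and $Z(\beta)$ when $\cB$ is the whole space.

\begin{lemma}\label{l:site}
For $\delta\in(0,1)$ there are $\eta,C>0$ such that, for $\beta\ge C$ and large $N$,
\[
Z(\beta)\le(C\beta^{-d/4})^{N^2},\qquad Z\big(\beta;\{\varrho(U_1)\ge2\delta\}\big)\le(C\beta^{-d/4-\eta})^{N^2}.
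\]
\end{lemma}

\begin{proof}
Let $\kappa\ge0$ and $\sigma=\beta^{-1/4+\kappa}$. Suppose first that $\Delta(U_j)\ge\sigma^{N^2}$ for some $j$. Keep only the plaquettes containing direction $j$, and integrate the other $d-1$ matrices by Lemma~\ref{l:J}. The Weyl density of $U_j$ cancels one of the resulting factors $1/\Delta(U_j)$. So this region contributes at most
\begin{equation}\label{e:reg1}
d\,e^{N^2(d-1)\gamma(\beta)+o(N^2)}\sigma^{-(d-2)N^2}\le\big(C\beta^{-d/4-(d-2)\kappa}\big)^{N^2}.
\end{equation}
In the remaining region, the product of the $d$ Weyl densities is at most
\begin{equation}\label{e:reg2}
\sigma^{dN^2}=\big(\beta^{-d/4+d\kappa}\big)^{N^2}.
\end{equation}
Taking $\kappa=0$ proves the first bound.

Next let $\cB=\{\varrho(U_1)\ge\delta,\ \varrho(U_2)\ge\delta\}$, an event that depends only on eigenvalues. For such eigenvalues, apply Lemma~\ref{l:orbit} with $\epsilon=\beta^{-1/4}$. The integral of $e^{-N^2\beta S}$ over the eigenvectors is then at most
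\[
(C\beta^{-\eta_1})^{N^2}+e^{-N^2\sqrt\beta/2}
\]
for some $\eta_1>0$. This factor multiplies \eqref{e:reg2}. Choosing $\kappa=\eta_1/2d$, we get $Z(\beta;\cB)\le(C\beta^{-d/4-\eta})^{N^2}$ for some $\eta>0$.

Finally, if $\varrho(U_1)\ge2\delta$, then $\varrho(U_2)\ge\delta$ or $\varrho(U_1U_2)\ge\delta$. The substitution $U_2\mapsto U_1U_2$ preserves Haar measure and increases $S$ by a factor at most $3$. So the event $\{\varrho(U_1)\ge2\delta\}$ has weight at most $Z(\beta;\cB)+Z(\beta/3;\cB)$.
\end{proof}

\subsection{General tori}

\begin{proof}[Proof of Theorem~\ref{t:torus}]
Choose a spanning tree of the box $\{0,\dots,L-1\}^d$ that contains the coordinate axes, and fix the gauge so that its edges carry $I$. Then $U_j:=Q_j((L-1)e_j)$ is the holonomy of the Polyakov loop at the origin.

There are $n=(d-1)(L^d-1)$ further edges. For such an edge put $R_e=Q_eU_j^{-1}$ if it wraps around in direction $j$, and $R_e=Q_e$ otherwise. Under Haar measure, the $U_j$ and the $R_e$ are independent and Haar distributed. Set
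\[
\widetilde S=\frac12\sum_e\|R_e-I\|_2^2+\frac12\sum_{j<k}\|[U_j,U_k]\|_2^2 .
\]
Each $R_e$ and each $U_jU_kU_j^*U_k^*$ is the holonomy of a loop. So \eqref{e:loopsmall} gives $\widetilde S\le C_LL^dS$. Conversely, setting all $R_e=I$ turns each plaquette into $I$ or into one of these commutators. So $L^dS\le C_L\widetilde S$. For an event $\cB$ depending on $(U_j)$, it follows that
\[
\int_{\cB}e^{-\cN\beta S}\le z_N(\beta/C_L)^n\,Z(\beta/C_L;\cB),
\qquad
\int e^{-\cN\beta S}\ge z_N(C_L\beta)^n\,Z(C_L\beta).
\]
By \eqref{e:GW} and Lemmas~\ref{l:lower} and~\ref{l:site},
\[
L^df_{N,L}=-\Big(\frac n2+\frac d4\Big)\log\beta+O(1).
\]
This is the first statement in \eqref{e:fL}, and the second follows from \eqref{e:finf}. The same estimates with $\cB=\{|\tr U_1|\le1-\delta\}$ give \eqref{e:collapse} for $j=1$ and $x=0$. The other cases follow from the lattice symmetries.
\end{proof}

\subsection{Twists}

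\begin{proof}[Proof of Theorem~\ref{t:twisted}]
By Lemma~\ref{l:lower}, we can choose $\beta_1$ so that $f_N^\theta\ge(d-1)\gamma(\beta)+5$ for $\beta\ge\beta_1$ and large $N$. Since $|S^{\theta'}-S^\theta|\le C|\theta'-\theta|$, a small enough $c$ gives
\begin{equation}\label{e:ftw}
f_N^{\theta'}\ge(d-1)\gamma(\beta)+4\qquad\text{whenever }|\theta'-\theta|\le c/\beta .
\end{equation}
Together with \eqref{e:finf}, this proves the first claim.

On the event $\{\max_{k\le K}|\tr U_1^k|\le1/K\}$, the spectral measure of $U_1$ is as close to uniform as we wish, provided that $K$ is large. Choose $K$ so that, for large $N$, replacing the eigenvalues of $U_1$ by those of $D$ in a suitable order changes $\beta S^{\theta'}$ by at most $1$. Make this replacement, keep only the plaquettes containing direction $1$, and apply Lemma~\ref{l:J}. As $\Delta(D)\ge1$, the event has weight at most $\exp\big(N^2((d-1)\gamma(\beta)+2)\big)$ for large $N$. Comparison with \eqref{e:ftw} proves the second claim.

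The last assertion holds because rational twists are dense.
\end{proof}

\subsection{The quenched model}

After reordering their entries, the matrices $D_j$ satisfy $\|D_j-D\|_2\to0$. Replacing them by $D$ changes the action and the traces in \eqref{e:lock} by $o(1)$, so we assume $D_j=D$. By conjugation invariance we may fix $U_1=D$. We write $\int^{\rm q}$ for integration over $V_2,\dots,V_d$.

\begin{lemma}\label{l:qlower}
For $\varepsilon>0$, large $\beta$ and large $N$, one has $f_N^{\rm q}\ge(d-1)\gamma(\beta)-\frac{d-2}2\log d-\varepsilon$.
\end{lemma}

\begin{proof}
Write $V_j=e^{X_j}$ with $X_1=0$, and suppose $\|X\|:=\max_j\|X_j\|\le1$. Then
\[
[U_j,U_k]=[[X_j-X_k,D],D]+O(\|X\|^2).
\]
Let $\lambda_a$ be the entries of $D$. For $\kappa\in(0,1)$ it follows that $S\le\frac1{2N}q(X)+C\|X\|^3$, where
\[
q(X)=\sum_{j<k}\sum_{a,b}\big(|\lambda_a-\lambda_b|^4+\kappa\big)\,|(X_j-X_k)_{ab}|^2 .
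\]
With $x_1=0$, the form $\sum_{j<k}(x_j-x_k)^2$ has eigenvalues $1,d,\dots,d$, and so determinant $d^{d-2}$. By \eqref{e:cN},
\[
\frac1{N^2}\log\Big(c_N^{d-1}\int e^{-N\beta q(X)/2}\,\dif X\Big)\longrightarrow
(d-1)\gamma(\beta)-\frac{d-2}2\log d-\frac{d-1}2\int\log\big(|1-z|^4+\kappa\big)\,\dif z ,
\]
where $\dif z$ is the uniform law on the circle. The last integral tends to $0$ as $\kappa\to0$.

The corresponding Gaussian measure has covariance at most $(N\beta\kappa)^{-1}$. By the standard net bound, $\|X\|\le C(\beta\kappa)^{-1/2}$ with probability at least $\frac12$. On this set, the cubic error and the variation of the Haar density together cost at most $C_\kappa\beta^{-1/2}$ in the free energy. Choose $\kappa$ small and then $\beta$ large.
\end{proof}

Let $\cP$ be the compact set of probability measures on $U(1)^d$ with uniform marginals. For $z,z'\in U(1)^d$ write $a_j=|z_j-z_j'|^2$, and define
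\[
I_n(\nu)=\iint\Big[\ell_n\Big(\sum_ja_j\Big)-\ell_n(a_1)\Big]\dif\nu\,\dif\nu,
\qquad
I(\nu)=\iint\log\Big(\sum_ja_j\Big)\,\dif\nu\,\dif\nu .
\]
For $\nu\in\cP$ we have $\iint\log a_j\,\dif\nu\,\dif\nu=0$. So the continuous functions $I_n$ increase to $I$ on $\cP$. In particular $I$ is lower semicontinuous, and
\begin{equation}\label{e:dini}
\min_{\mathcal K}I_n\uparrow\min_{\mathcal K}I\qquad\text{for every nonempty compact }\mathcal K\subset\cP .
\end{equation}
The minimizers of $I$ are the locked configurations predicted in \cite{BS08}.

\begin{lemma}\label{l:amgm}
For $\nu\in\cP$ one has $I(\nu)\ge\log d$. If equality holds, then $\max_\pm|\int z_jz_k^{\pm1}\,\dif\nu|=1$ for all $j<k$. In particular $\mathcal E_d=I(\mathrm{Haar})>\log d$.
\end{lemma}

\begin{proof}
Concavity gives $\log\sum_ja_j\ge\log d+\frac1d\sum_j\log a_j$, and we integrate. Equality forces $a_1=\dots=a_d$ for all $z,z'$ in the support of $\nu$. The support projects onto the whole circle in each coordinate. So on the support, $z_k$ is the image of $z_j$ under an isometry of the circle, that is, $z_k=\omega z_j^{\pm1}$.
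\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:quenched}]
Fix a small $\varepsilon>0$.

\emph{Step 1: the one-loop inequality.} Apply Proposition~\ref{p:oneloop} with $L=1$ and $\pi$ the point mass at $D$. By Lemma~\ref{l:J},
\[
\int e^{-N^2\beta S^\parallel}\le e^{N^2(d-1)\gamma(\beta)+o(N^2)}.
\]
Restricting to $\|U_k-I\|\le\beta^{-1/2}$ for $k\ge2$ and using \eqref{e:ball} gives $\int e^{-N^2\beta S}\ge(c\beta^{-1/2})^{(d-1)N^2}$. So \eqref{e:H} holds for large $N$, with $K$ depending only on $d$.

A Haar unitary can be written as $VD'V^*$, where $V$ is Haar and independent of the ordered eigenvalues $D'$. Moreover $\|D'-D\|_2\to0$ in probability. The function $\beta S-\Psi_1$ is Lipschitz in $\|\cdot\|_2$, uniformly in $N$. Hence its quenched integral is at most $e^{o(N^2)}$ times its Haar integral. For each $n$, large $\beta$ and large $N$, we obtain
\begin{equation}\label{e:qone}
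\int^{\rm q}e^{-N^2(\beta S-\Psi_1)}\le e^{N^2((d-1)\gamma(\beta)+2\varepsilon)} .
\end{equation}

\emph{Step 2: the open lines.} Let $\cB$ be the event that \eqref{e:lock} fails. Let $\cP_\delta$ be the compact set of $\nu\in\cP$ such that $\max_\pm|\int z_jz_k^{\pm1}\,\dif\nu|\le1-\delta$ for some $j<k$. By Lemma~\ref{l:amgm}, $\min_{\cP_\delta}I=\log d+b$ for some $b>0$ depending only on $d$ and $\delta$. By \eqref{e:dini} we can fix $n$ such that
\[
I_n\ge\log d-\varepsilon\ \text{ on }\cP,\qquad I_n\ge\log d+b-\varepsilon\ \text{ on }\cP_\delta .
\]
We claim that there is $s_0>0$ such that, for large $N$, every quenched configuration with $S\le s_0$ satisfies
\begin{equation}\label{e:Psilow}
\Psi_1\ge\frac{d-2}2\big(\log d+b\,1_{\cB}-2\varepsilon\big).
\end{equation}
If not, take counterexamples with $N\to\infty$ and $S\to0$. Along a subsequence, $1_{\cB}$ is constant and all $W_w$ converge. By \eqref{e:loopsmall} the limit of $W_w$ depends only on $[w]$, and it is a positive definite function on $\Z^d$. By Bochner's theorem it equals $\int z^{[w]}\,\dif\nu$ for some probability measure $\nu$.

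The marginals of $\nu$ are uniform, and $\nu\in\cP_\delta$ if the configurations lie in $\cB$. By \eqref{e:Tw}, $\cT(T_w)\to\iint(z\overline{z'})^{[w]}\,\dif\nu\,\dif\nu$. Since $2-z_j\overline{z'_j}-\overline{z_j}z'_j=a_j$, this gives $\Psi_1\to\frac{d-2}2I_n(\nu)$. This contradicts the failure of \eqref{e:Psilow}, and the claim is proved.

\emph{Step 3: locking.} By \eqref{e:qone} and \eqref{e:Psilow},
\[
\int^{\rm q}1_{\cB}\,e^{-N^2\beta S}\le e^{-N^2\beta s_0}
+\exp\Big(N^2\Big[(d-1)\gamma(\beta)+2\varepsilon-\frac{d-2}2(\log d+b-2\varepsilon)\Big]\Big).
\]
The same bound holds without $1_{\cB}$ and with $b=0$. For large $\beta$ the first term is negligible. Take $\varepsilon$ small compared with $b$ and $\delta$, and use Lemma~\ref{l:qlower}. We obtain $\PP(\cB)\le e^{-bN^2/4}$, together with the first statement in \eqref{e:fq}.

\emph{Step 4: the infinite lattice.} Now let $\pi$ be Haar measure and $L>\max(n,\log\beta)$. Fix the gauge so that the edges in direction $1$ that do not wrap around carry $I$. Restrict all other edges to lie within $\beta^{-1/2}$ of $I$. By \eqref{e:ball},
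\[
\int e^{-\cN\beta S}\ge(c\beta^{-1/2})^{(d-1+1/L)\cN}.
\]
Together with \eqref{e:star} and \eqref{e:GW}, this shows that \eqref{e:H} holds for large $N$, with $K$ depending only on $d$.

For $|w|\le n<L$, open lines have $W_w=0$. Loops have $1-\avg|W_w|^2\le C_wS$, by \eqref{e:loopsmall}. Therefore
\[
\Psi_1\ge\frac{d-2}2I_n(\mathrm{Haar})-C_nS .
\]
Insert this in \eqref{e:oneloop}, use \eqref{e:star}, and let $L\to\infty$. For large $\beta$ and large $N$ we obtain
\[
f_{N,\infty}(\beta+C_n)\le(d-1)\gamma(\beta)-\frac{d-2}2I_n(\mathrm{Haar})+2\varepsilon .
\]
Finally, $I_n(\mathrm{Haar})\uparrow\mathcal E_d$ as $n\to\infty$, and $\gamma(\beta)-\gamma(\beta+C_n)\to0$ as $\beta\to\infty$. Choosing first $n$ and then $\beta$ large gives the second statement in \eqref{e:fq}.
\end{proof}

\begin{remark}
The assumption $d\ge3$ cannot be dropped. For $d=2$ the single-site partition function is $\sum_\lambda a_\lambda/d_\lambda$. By the proof of Lemma~\ref{l:J}, it lies between $z_N(\beta)$ and $e^{o(N^2)}z_N(\beta)$. Since $f_{N,\infty}=N^{-2}\log z_N(\beta)$ in two dimensions, the two free energies then agree in the limit at every coupling.
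\end{remark}

\end{document}
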